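\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theoremAlph}{Theorem}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\BE}{\widetilde{\mathrm{Ric}}{}}
\newcommand{\Hess}{\mathrm{Hess}}

\title{Conformal changes and surgery for positive Bakry--\'Emery Ricci curvature}
\author{Claude}
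\date{Autonomous unpublished manuscript}
\keywords{Bakry--\'Emery Ricci curvature, surgery, conformal change, 5-manifolds}
\subjclass[2020]{53C20, 53C21, 57R65}

\begin{document}

\begin{abstract}
We give short, self-contained proofs of the theorems of Reiser and Tripaldi on connected sums and higher surgeries for positive Bakry--\'Emery Ricci curvature. The main tool is a conformal change that puts a weighted metric into standard form near a submanifold of codimension at least three. It also removes all geometric hypotheses from the theorem on higher surgeries. The application to simply-connected spin 5-manifolds then follows by a bordism argument, which covers all closed, simply-connected manifolds of dimensions 5, 6 and 7.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi\colon S^a\times D^{b+1}\hookrightarrow M^n$ be an embedding, where $n=a+b+1$. \emph{Surgery along $\varphi$} replaces its image by $D^{a+1}\times S^b$, and we write $M_\varphi$ for the resulting manifold. By Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL80}, any surgery with $b\geq2$ preserves the existence of a metric of positive scalar curvature. The surgery theorems for positive Ricci curvature \cite{SY91,Wr98,Re23} ask for much more, namely for a metric of a special form on a wide tube around the sphere. Reiser and Tripaldi \cite{RT24} discovered that the situation improves in the presence of a weight.

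\begin{definition}
A \emph{weighted metric} $(g,e^{-f})$ consists of a Riemannian metric $g$ and a smooth function $f$. For $q\in(0,\infty]$, its \emph{Bakry--\'Emery Ricci tensor} \cite{BE85} is
\[ \BE_q=\Ric^g+\Hess(f)-\tfrac1q\,df\otimes df. \]
This tensor does not change when $g$ is multiplied by a positive constant and a constant is added to $f$. We call weighted metrics related in this way \emph{equivalent}.
\end{definition}

The main results of \cite{RT24} are a theorem on connected sums for $\BE_q>0$ and a theorem on higher surgeries for $\BE_\infty>0$, with an application to 5-manifolds. The proofs combine a weighted version of Perelman's gluing theorem, local flexibility \cite{BH22}, curvature formulae for Riemannian submersions, and solutions to a system of differential inequalities from \cite{Re23}. The surgery sphere has to be round and totally geodesic, and the application requires a long construction of links of such spheres. More recently, Li \cite{Li26} used the gluing results of \cite{RT24} to obtain $\BE_\infty>0$ on all homotopy spheres of dimension at least 7.

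\begin{question}\label{Q:main}
Can one perform surgery for $\BE_\infty>0$ without knowing anything about the geometry along the sphere?
\end{question}

We answer this affirmatively for $a,b\geq2$, by an argument that uses none of the tools just listed. It rests on the following deformation result. Let $N$ be a closed manifold, possibly a point, and let $y$ be the coordinate on $\R^k$. A metric defined near $N\times\{0\}\subseteq N\times\R^k$ is \emph{adapted} if at the points of $N\times\{0\}$ it has the form $h+|dy|^2$ for some metric $h$ on $N$. Every metric becomes adapted after a change of tubular neighbourhood.

\begin{theoremAlph}\label{T:deform}
Let $q\in(0,\infty]$ and $k\geq3$. Let $(g_0,e^{-f_0})$ and $(g_1,e^{-f_1})$ be weighted metrics of $\BE_q>0$ on a neighbourhood $U$ of $N\times\{0\}$ in $N\times\R^k$, with $g_0$ and $g_1$ adapted. Then $U$ carries a weighted metric of $\BE_q>0$ that equals $(g_0,e^{-f_0})$ outside an arbitrarily small neighbourhood of $N\times\{0\}$ and is equivalent to $(g_1,e^{-f_1})$ near $N\times\{0\}$.
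\end{theoremAlph}

Local flexibility requires the two weighted metrics to have the same 1-jet along $N$. Here they need not even induce the same metric on $N$. The idea is that the Hessian of the weight can cancel the Hessian term in the conformal transformation law for $\Ric$, leaving only a Laplacian, as for scalar curvature. A conformal factor $|y|^{-2\delta}$ then produces curvature of order $\delta/|y|^2$ in all directions, which absorbs the error of a slow interpolation. This transformation law is known under the name \emph{time change}, see Sturm \cite{St14} and Han--Sturm \cite{HS19}. Singular conformal factors were used for surgery on scalar curvature by Schoen--Yau \cite{SY79}. For $N$ a point, a related deformation into a cone with a power weight appears in Hupp--Naber--Wang \cite{HNW23}.

The next three theorems carry the same letters as their counterparts in \cite{RT24}. Following that paper, and Burdick \cite{Bu19} in the unweighted case, a \emph{weighted core metric} with respect to $q$ on $M^n$ is a weighted metric of $\BE_q>0$ containing an isometrically embedded hemisphere of the unit sphere $S^n$ on which the weight is constant.

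\begin{theoremAlph}\label{T:sums}
Let $q\in(0,\infty]$ and let $M_0,\dots,M_\ell$ be closed $n$-manifolds. If $M_0$ has a weighted metric of $\BE_q>0$ and each of $M_1,\dots,M_\ell$ has a weighted core metric with respect to $q$, then $M_0\#\dots\#M_\ell$ has a weighted metric of $\BE_q>0$.
\end{theoremAlph}

\begin{theoremAlph}\label{T:surgery}
Let $(g,e^{-f})$ be a weighted metric of $\BE_\infty>0$ on $M$ and let $\varphi\colon S^a\times D^{b+1}\hookrightarrow M$ be any embedding with $a,b\geq2$ and $a+b+1=\dim M$. Then $M_\varphi$ has a weighted metric of $\BE_\infty>0$ that equals $(g,e^{-f})$ outside the image of $\varphi$.
\end{theoremAlph}

Since $\varphi$ may be restricted to a smaller disc, the change can be confined to any neighbourhood of $\varphi(S^a\times\{0\})$. In \cite[Theorem C]{RT24} this sphere is assumed to be round and totally geodesic, with $f$ constant on it and of vanishing normal derivative.

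Theorem \ref{T:deform} reduces both results to rotationally symmetric problems, which we solve directly with smooth functions. As in \cite{RT24}, the weight compensates for the convexity of a warping function. Our cap in Lemma \ref{L:cap} is a smooth variant of those in \cite[Lemma 5.5]{RT24} and \cite[Section 4]{Li26}.

With no hypotheses left to verify in Theorem \ref{T:surgery}, the bordism argument of Gromov--Lawson \cite{GL80} applies.

\begin{theoremAlph}\label{T:low}
Every closed, simply-connected manifold of dimension $5$, $6$ or $7$ has a weighted metric of $\BE_\infty>0$.
\end{theoremAlph}

The case of spin 5-manifolds is \cite[Theorem D]{RT24}. On a closed manifold $M$, the condition $\BE_\infty>0$ gives $\BE_q>0$ for some finite $q$, and then $M\times S^p$ has a metric of $\Ric>0$ for all $p\geq\max\{2,q\}$ by Lott \cite[Section 2]{Lo03}. Hence:

\begin{corollaryAlph}
If $M$ is as in Theorem \ref{T:low}, then $M\times S^p$ has a metric of positive Ricci curvature for all large $p$.
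\end{corollaryAlph}

Section \ref{S:prelim} contains the curvature formulae we need. Theorems \ref{T:deform}--\ref{T:low} are proved in Sections \ref{S:deform}--\ref{S:low}, in this order. The gluing theorem \cite[Theorem A]{RT24} plays no role in these proofs. For completeness we give a one-step proof of it in Appendix \ref{A:gluing}.

\section{Preliminaries}\label{S:prelim}

Manifolds are connected, $ds_m^2$ is the unit round metric on $S^m$, and $\Delta=\mathrm{tr}\,\Hess$. We fix a smooth non-decreasing function $\chi\colon\R\to[0,1]$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. Note that $\BE_q>0$ is preserved under Riemannian products with manifolds of $\Ric>0$, where the weight is pulled back to the product.

\subsection{Conformal changes}

\begin{lemma}\label{L:conformal}
On an $n$-manifold, let $\bar g=e^{2u}g$ and $\bar f=f+(n-2)u$. Then
\[ \BE_q^{\bar g,\bar f}=\BE_q^{g,f}-\big(\Delta u-\langle du,df\rangle\big)g-\Big(1+\frac{n-2}{q}\Big)\big((n-2)\,du\otimes du+du\otimes df+df\otimes du\big), \]
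where the right-hand side is computed with $g$.
\end{lemma}

\begin{proof}
Add the standard formulae \cite[1.159]{Be87}
\begin{align*}
\Ric^{\bar g}&=\Ric^g-(n-2)\big(\Hess(u)-du\otimes du\big)-\big(\Delta u+(n-2)|du|^2\big)g,\\
\Hess^{\bar g}(\bar f)&=\Hess(\bar f)-du\otimes d\bar f-d\bar f\otimes du+\langle du,d\bar f\rangle g,
\end{align*}
subtract $\frac1q d\bar f\otimes d\bar f$, and insert $\bar f=f+(n-2)u$.
\end{proof}

\subsection{Rotationally symmetric weighted metrics}

For $g=dt^2+\beta(t)^2ds_m^2$ and $f=f(t)$, the eigenvalues of $\BE_q$ in the radial and spherical directions are
\begin{equation}\label{EQ:warped}
-m\frac{\beta''}{\beta}+f''-\frac{f'^2}{q}\qquad\text{and}\qquad-\frac{\beta''}{\beta}+(m-1)\frac{1-\beta'^2}{\beta^2}+f'\frac{\beta'}{\beta}.
\end{equation}
Introduce the coordinate $z$ with $dt=\beta\,dz$, so that $g=\beta^2(dz^2+ds_m^2)$, and denote $z$-derivatives by a dot. We call
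\[ (v,w)=(\dot\beta/\beta,\,-\dot f) \]
the \emph{profile} of the weighted metric. Any two smooth functions of $z$ form the profile of a weighted metric, which is unique up to equivalence. We have $\beta'=v$, $\beta\beta''=\dot v$, $\beta f'=-w$ and $\beta^2f''=-\dot w+vw$. Multiplying \eqref{EQ:warped} by $\beta^2$ therefore shows that $\BE_q>0$ if and only if
\begin{align}
-m\dot v-\dot w+vw-w^2/q&>0,\label{EQ:rad}\\
-\dot v+(m-1)(1-v^2)-vw&>0.\label{EQ:sph}
\end{align}
The unit sphere $S^{m+1}$ with $f=0$ has $\beta=1/\cosh z$ and profile $(-\tanh z,0)$. Its poles are at $z=\pm\infty$ and its equator is at $z=0$.

\section{Local deformations}\label{S:deform}

\begin{proof}[Proof of Theorem \ref{T:deform}]
Put $r=|y|$ and $n=\dim N+k$, and fix $r_0\in(0,1]$ such that $\{r\leq r_0\}$ lies in the prescribed neighbourhood. We will choose smooth functions $\tau(r)\in[0,1]$ and $\psi(r)\geq0$ and set
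\[ g=(1-\tau)g_0+\tau g_1,\qquad f=(1-\tau)f_0+\tau f_1,\qquad u=\int_r^{r_0}\psi(s)\,\frac{ds}{s}. \]
The required weighted metric will be given by $\bar g=e^{2u}g$ and $\bar f=f+(n-2)u$.

We start with estimates on $\{0<r\leq r_0\}$ that hold whenever
\begin{equation}\label{EQ:slow}
r|\tau'|+r^2|\tau''|\leq\eta\leq1.
\end{equation}
We work in finitely many fixed product charts, and no constant depends on $\tau$, $\eta$ or $\psi$. The coefficients of $g$ and $g^{-1}$ are bounded. Since $g_0$ and $g_1$ are adapted, $\langle dy_i,dy_j\rangle_g=\delta_{ij}+O(r)$. By \eqref{EQ:slow}, the first derivatives of $g$ and $f$ are $O(1+\eta/r)$ and their second derivatives are $O(1+\eta/r^2)$. As $\log r$ has Euclidean Laplacian $(k-2)/r^2$, the coordinate expressions for the curvature and the Laplacian give
\[ r^2\,\BE_q^{g,f}=O(r+\eta),\qquad r|df|=O(r+\eta),\qquad r^2\Delta\log r=k-2+O(r+\eta). \]
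Moreover, $|du|=O(\psi/r)$ and $-\Delta u=\psi\,\Delta\log r+\psi'|dr|^2/r$. By Lemma \ref{L:conformal} there is thus a constant $C>0$ such that
\begin{equation}\label{EQ:loss}
r^2\,\BE_q^{g,f}\geq-C(r+\eta)g
\end{equation}
and, wherever $\psi'\geq0$,
\[ \BE_q^{\bar g,\bar f}\geq\BE_q^{g,f}+\frac{\psi}{r^2}\big(k-2-C(r+\eta+\psi)\big)g. \]
Fix $\rho=\min\{r_0,1/(6C)\}$. Since $k\geq3$, we obtain
\begin{equation}\label{EQ:gain}
\BE_q^{\bar g,\bar f}\geq\BE_q^{g,f}+\frac{\psi}{2r^2}\,g\qquad\text{wherever }\psi'\geq0\text{ and }r,\eta,\psi\leq\rho.
\end{equation}
We now define $\tau$ and $\psi$, moving towards $r=0$.

\emph{Step 1: Switching on $\psi$.} For $r\geq\rho/2$ let $\tau=0$ and $\psi=\delta\chi(2-2r/\rho)$. Then $(\bar g,\bar f)=(g_0,f_0)$ for $r\geq\rho$. On the compact set $\{\rho/2\leq r\leq\rho\}$, the pair $(\bar g,\bar f)$ converges smoothly to $(g_0,f_0)$ as $\delta\to0$. Fix $\delta\in(0,\rho)$ for which it has $\BE_q>0$ there.

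\emph{Step 2: Interpolating.} Fix $0<\eta<\min\{\rho/2,\delta/(4C)\}$ and let $\tau=\chi(\varepsilon\log(\eta/r))$, with $\varepsilon>0$ so small that \eqref{EQ:slow} holds. Then $\tau=0$ for $r\geq\eta$, and $\tau=1$ for $r\leq r_1:=\eta e^{-1/\varepsilon}$. Let $\psi=\delta$ on $[r_1,\rho/2]$. For $\eta\leq r\leq\rho/2$ we have $(g,f)=(g_0,f_0)$, so \eqref{EQ:gain} gives positivity. For $r_1\leq r\leq\eta$, inequalities \eqref{EQ:loss} and \eqref{EQ:gain} give
\[ r^2\,\BE_q^{\bar g,\bar f}\geq(\delta/2-2C\eta)g>0. \]

\emph{Step 3: Switching off $\psi$.} For $r\leq r_1$ let $\psi=\delta\chi(r/r_1)$. Here $(g,f)=(g_1,f_1)$ and $\psi'\geq0$, so \eqref{EQ:gain} again gives positivity. Near $r=0$ the function $u$ is constant. Hence $(\bar g,e^{-\bar f})$ is smooth and equivalent to $(g_1,e^{-f_1})$ there.
\end{proof}

\begin{corollary}\label{C:standard}
Let $N$ be a point or a unit sphere of dimension at least $2$, and let $k\geq3$. Let $(g,e^{-f})$ be a weighted metric of $\BE_q>0$ on $M$ and $\varphi\colon N\times D^k\hookrightarrow M$ an embedding of codimension zero. Keeping $\BE_q>0$, one can change $(g,e^{-f})$ in the interior of the image of $\varphi$ so that near $N\times\{0\}$ its pull-back is equivalent to
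\begin{equation}\label{EQ:model}
g_1=g_N+dr^2+\sin^2(r)\,ds_{k-1}^2,\qquad f_1=0.
\end{equation}
\end{corollary}

\begin{proof}
Orthogonal projection and the Gram--Schmidt process deform the frame $(\partial_{y_i}\varphi)$ along $\varphi(N\times\{0\})$, through transverse frames, into an orthonormal normal frame $(e_i)$. The map $\hat\varphi(x,y)=\exp_{\varphi(x,0)}(\sum y_ie_i)$ pulls $g$ back to an adapted metric. By uniqueness of tubular neighbourhoods and isotopy extension \cite[Sections 4.5 and 8.1]{Hi76}, there is a diffeomorphism $\Phi$ of $M$, supported in the interior of the image of $\varphi$, with $\Phi\circ\varphi=\hat\varphi$ near $N\times\{0\}$. After pulling back $(g,e^{-f})$ by $\Phi$, we may thus assume that $\varphi^*g$ is adapted. The metric $g_1$ is adapted and has $\Ric>0$, so Theorem \ref{T:deform} applies.
\end{proof}

\section{Connected sums}\label{S:sums}

\begin{proof}[Proof of Theorem \ref{T:sums}]
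By induction we may take $\ell=1$. First let $n=m+1\geq3$.

By Corollary \ref{C:standard}, after passing to an equivalent weighted metric, $M_0$ contains a ball $\{z\leq z_0\}$ of the unit sphere with $f=0$, where $z_0<0$. Likewise $M_1$ contains the hemisphere $\{z\geq0\}$ with $f=0$, and we enlarge it slightly. In normal coordinates around its boundary, $f$ and the difference between $g$ and the round metric vanish on one side, hence to infinite order along the boundary. Cutting them off at distance $\varepsilon$ is therefore a change that tends to $0$ in $C^2$ as $\varepsilon\to0$. So we may assume that $M_1$ contains a round ball $\{z\geq z_1\}$ with $f=0$, where $z_1<0$.

Choose compact intervals $I_1\subseteq(z_1,0)$ and $I_0\subseteq(-\infty,z_0)$. Delete the ball $\{z>\max I_1\}$ from $M_1$ and the ball $\{z<\min I_0\}$ from $M_0$, and join the boundaries by a cylinder $J\times S^m$. This gives $M_0\#M_1$, where either orientation can be realised by using a reflection of $S^m$. Translate the coordinates so that $I_1,J,I_0$ are consecutive intervals. It suffices to find a profile on their union that satisfies \eqref{EQ:rad} and \eqref{EQ:sph} and is the given round profile near the two outer endpoints. Indeed, the associated weighted metric then fits smoothly with suitable equivalent copies of those on $M_0$ and $M_1$.

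On $I_0\cup I_1$ we keep the given function $v$. It satisfies $\dot v<0$ and $\lambda<v<1-\lambda$ for some $\lambda>0$. We set $w=\delta\zeta$ there, where $\zeta$ is a fixed smooth function that equals $0$ near the outer endpoints and $1$ near the endpoints adjacent to $J$. Fix $0<\delta<\lambda\min\{1,q\}$ so small that \eqref{EQ:rad} and \eqref{EQ:sph} still hold on $I_0\cup I_1$.

On $J$ we set $w=\delta$. As long as $\lambda<v<1-\lambda$, the left-hand sides of \eqref{EQ:rad} and \eqref{EQ:sph} are at least
\[ -m\dot v+\delta(\lambda-\delta/q)\qquad\text{and}\qquad-\dot v+\lambda-\delta. \]
Both are positive if $\dot v<c$, for a constant $c>0$ independent of $J$. Finally, take $J$ of length greater than $1/c$. Then $v$ extends smoothly over $J$ with $\lambda<v<1-\lambda$ and $\dot v<c$, by interpolating linearly and rounding the corners.

If $n=2$, the trace of $\BE_q>0$ gives $2K+\Delta f>0$, where $K$ is the Gauss curvature. Integrate this over the complement of the hemisphere in $M_1$, whose boundary is a geodesic along which $df=0$. By Gauss--Bonnet the complement is a disc, so $M_1=S^2$ and there is nothing to prove. The case $n=1$ is vacuous, as $f''>0$ is impossible on a circle.
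\end{proof}

\section{Higher surgeries}\label{S:surgery}

In this section $q=\infty$. We first open up a round ball into a cylindrical end.

\begin{lemma}\label{L:neck}
Let $b\geq2$ and $z_0<0$. There is a rotationally symmetric weighted metric of $\BE_\infty>0$ on $\R\times S^b$ that is the unit round metric with $f=0$ for $z\geq z_0$, and whose end $z\to-\infty$ has the form
\[ dt^2+\mu^2ds_b^2,\qquad f=F(t),\qquad t\in(-\infty,0], \]
where $\mu>0$ is constant, $F'$ is bounded and $F''>0$.
\end{lemma}

\begin{proof}
Let $v_0=-\tanh z$ and fix $\lambda\in(v_0(z_0),1)$. Choose a smooth function $v$ with $v=v_0$ for $z\geq z_0$, with $v=0$ for $z\ll0$, and with
\[ 0\leq v\leq\min\{v_0,\lambda\},\qquad\dot v<(1-\lambda)^2\qquad\text{for }z\leq z_0. \]
To obtain it, follow $v_0$ a little to the left of $z_0$, level off below $\lambda$, and descend slowly to $0$. Put $w=b(v_0-v)$. The profile $(v,w)$ is round for $z\geq z_0$. For $z\leq z_0$ we have $0\leq w\leq b(1-v)$. So the left-hand side of \eqref{EQ:rad} is $-b\dot v_0+vw>0$, and that of \eqref{EQ:sph} is at least
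\[ -\dot v+(b-1)(1-v^2)-bv(1-v)=-\dot v+(1-v)(b-1-v)\geq-\dot v+(1-\lambda)^2>0. \]
For $z\ll0$ the function $\beta$ is a constant $\mu$, and $df/dt=(b/\mu)\tanh z$ is bounded and has positive derivative.
\end{proof}

Next we close up such an end, this time collapsing a sphere of radius $1$.

\begin{lemma}\label{L:cap}
Let $a\geq2$, and let $F\colon(-\infty,0]\to\R$ be smooth with $|F'|\leq\Lambda$ and $F''>0$. Then $D^{a+1}$ has a weighted metric of $\BE_\infty>0$ that, in a collar $(-\sigma,0]\times S^a$ of the boundary, is $dt^2+ds_a^2$ with $f=F(t)$.
\end{lemma}

\begin{proof}
For $\varepsilon\in(0,\frac12)$ let $t_1=\varepsilon\arccos\varepsilon>\varepsilon$, and let $\alpha(t)=\varepsilon\sin(t/\varepsilon)$ on $[0,t_1]$. Then $\alpha(t_1)<1$ and $\alpha'(t_1)=\varepsilon$. Extend $\alpha$ to a smooth concave function on some interval $[0,T]$ with $\alpha=1$ near $T$. On $D^{a+1}$ take the metric $dt^2+\alpha^2ds_a^2$ and the function $f$ given by
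\[ f'(t)=\chi(t/\varepsilon)F'(t-T),\qquad f(T)=F(0). \]
Both are smooth at the centre, and have the required form near the boundary after shifting $t$ by $T$.

On $[0,t_1]$ the Ricci curvature is $a/\varepsilon^2$. Let $C=\max\chi'$. Since $F''>0$, $\chi(t/\varepsilon)\leq Ct/\varepsilon$ and $0\leq\alpha'/\alpha\leq1/t$, both eigenvalues $f''$ and $f'\alpha'/\alpha$ of $\Hess(f)$ are at least $-C\Lambda/\varepsilon$. So $\BE_\infty>0$ there for small $\varepsilon$.

On $[t_1,T]$ we have $f''>0$, $\alpha''\leq0$, $0\leq\alpha'\leq\varepsilon$ and $\alpha\leq1$. Hence the radial eigenvalue in \eqref{EQ:warped} is positive, and the spherical one is at least $(1-\varepsilon^2-\Lambda\varepsilon)/\alpha^2$. This too is positive for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surgery}]
Apply Corollary \ref{C:standard} with $N=S^a$ and $k=b+1$, and pass to an equivalent weighted metric. Near $\varphi(S^a\times\{0\})$ we then have the product of $(S^a,ds_a^2)$ with a ball in the unit sphere $S^{b+1}$, and $f=0$. Remove the centre of this ball and apply Lemma \ref{L:neck} to the second factor, with $z_0$ sufficiently negative. This gives a weighted metric of $\BE_\infty>0$ on $M\setminus\varphi(S^a\times\{0\})$ with an end
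\[ dt^2+ds_a^2+\mu^2ds_b^2,\qquad f=F(t),\qquad t\in(-\infty,0]. \]
Replace this end by the product of the disc from Lemma \ref{L:cap} with $(S^b,\mu^2ds_b^2)$. The product has $\BE_\infty>0$ because $b\geq2$, and near its boundary it coincides with the piece it replaces. So we obtain a smooth weighted metric of $\BE_\infty>0$. The attaching map is the identity of $S^a\times S^b$ in the coordinates given by $\varphi$, so the manifold is $M_\varphi$. Undoing the initial equivalence restores $(g,e^{-f})$ outside the image of $\varphi$.
\end{proof}

\section{Simply-connected manifolds}\label{S:low}

We use two classical facts from differential topology.
\begin{enumerate}
\item[(T1)] $\Omega_n^{Spin}=0$ for $n=5,6,7$ \cite{Mi63}. Further, $\Omega_6^{SO}=\Omega_7^{SO}=0$, and $\Omega_5^{SO}\cong\Z/2$ is generated by the Wu manifold $SU(3)/SO(3)$, which is simply-connected and not spin \cite[\S17]{MS74}, \cite{Ba65}.
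\item[(T2)] Let $W$ be a compact, simply-connected cobordism between closed, simply-connected $n$-manifolds $M_0$ and $M_1$, where $n\geq5$. If both maps $\pi_2(M_i)\to\pi_2(W)$ are onto, then $W$ is built from $M_0\times[0,1]$ using only handles of index $j$ with $3\leq j\leq n-2$.
\end{enumerate}
Fact (T2) is Smale's handle cancellation \cite{Sm62}, see \cite[\S\S6--8]{Mi65}. One first removes the handles of index $0,1,n,n+1$. As $H_2(W,M_0)=0$, all 2-handles cancel against 3-handles, and dually all $(n-1)$-handles cancel against $(n-2)$-handles.

\begin{proof}[Proof of Theorem \ref{T:low}]
Let $M^n$ be as in the theorem. If $M$ is spin, it is spin bordant to $M_0=S^n$ by (T1). Otherwise it is oriented bordant to a simply-connected non-spin manifold $M_0$, namely to the Wu manifold or to the non-trivial linear $S^{n-2}$-bundle over $S^2$, which bounds a disc bundle. In each case $M_0$ has a metric of $\Ric>0$: the Wu manifold is a symmetric space of compact type, and for the sphere bundle see \cite[9.70]{Be87}.

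Let $W$ be a connected cobordism from $M_0$ to $M$, spin in the first case and oriented in the second. Surgeries on circles in its interior, respecting this structure, make $W$ simply-connected. As $\dim W\geq6$, classes in the kernel of $w_2\colon\pi_2(W)\to\Z/2$ are represented by embedded spheres with trivial normal bundle, so further surgeries make $w_2$ injective. In the spin case $\pi_2(W)=0$. In the non-spin case $w_2$ is non-zero on $\pi_2(M_0)$ and on $\pi_2(M)$, so both surject onto $\pi_2(W)\cong\Z/2$.

Thus (T2) applies. A handle of index $j$ changes the boundary by a surgery with $a=j-1\geq2$ and $b=n-j\geq2$. Starting from $M_0$ with a constant weight, we apply Theorem \ref{T:surgery} once for each handle.
\end{proof}

\begin{remark}
Theorem \ref{T:surgery} also contains \cite[Theorem 6.1]{RT24}, which concerns closed, $(2m-1)$-connected, $2m$-parallelisable manifolds of dimension $4m+1$. By \cite[Theorem 7.1]{CW17}, the connected sum of such a manifold with a suitable homotopy sphere bounds a disc with $(2m+1)$-handles attached. It therefore arises from $S^{4m+1}$ by surgeries with $a=b=2m$.
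\end{remark}

\appendix

\section{The gluing theorem}\label{A:gluing}

The following weighted version of Perelman's gluing theorem \cite{Pe97} is due to Reiser--Tripaldi \cite[Theorem A]{RT24} and, independently, Ketterer \cite{Ke24}. We keep Perelman's idea that the corner carries positive curvature, but smooth it in a single step, in the manner of a regularised maximum. For the outward unit normal $\nu$ of a boundary, let $\II=g(\nabla\nu,\cdot)$ and $H^f=\mathrm{tr}\,\II-\nu(f)$.

\begin{theorem}
Let $q\in(0,\infty]$ and let $(M_i,h_i,e^{-f_i})$, $i=1,2$, have $\BE_q>0$. Identify a boundary component of $M_1$ with one of $M_2$ by an isometry under which $f_1=f_2$, and call it $X$. If $\II_1+\II_2\geq0$ and $H_1^{f_1}+H_2^{f_2}\geq0$ on $X$, then $M_1\cup_XM_2$ has a smooth weighted metric of $\BE_q>0$ that equals the given ones outside an arbitrarily small neighbourhood of $X$.
\end{theorem}

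\begin{proof}
Normal coordinates identify a small neighbourhood $U$ of $X$ with a neighbourhood of $\{0\}\times X$ in $\R\times X$, with $M_1$ on the side $t\leq0$. We describe a weighted metric $(dt^2+g_t,e^{-f_t})$ by the pair $P=(g_t,f_t)$. For a symmetric 2-tensor $\kappa$ and a function $\psi$ on $X$ put
\[ L(\kappa,\psi)=\tfrac12\kappa+\big(\tfrac12\mathrm{tr}_{g_t}\kappa-\psi\big)dt^2. \]
Then $L(P')=\II+H^fdt^2$ on each slice, with respect to $\partial_t$. By the Gauss, Codazzi and Riccati equations,
\begin{equation}\label{EQ:second}
\BE_q(P)=-L(P'')+R,
\end{equation}
where $R$ is a smooth function of the 2-jet of $P$ that does not involve $P''$.

Extend the two given pairs $P_1,P_2$ smoothly over $U$. They agree on $X$, so $P_1-P_2=tQ$ with $Q$ smooth. The hypotheses say that $L(Q)\geq0$ on $X$. To make this strict, add $t\psi\cdot(h_1|_X,-1)$ to $P_1$, where $\psi$ is supported in $U$, positive on $X$, and so small in the strong $C^2$-topology that $\BE_q>0$ persists on $M_1$.

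Let $\rho\colon\R\to[0,\infty)$ be smooth and zero on $(-\infty,-1]$, with $\rho''$ an even function of integral $1$ that is positive on $(-1,1)$ and zero elsewhere. Then $\rho(s)-\rho(-s)=s$. Let $(\chi_j)_{j\geq1}$ be a locally finite partition of unity on $X$ with compact supports. (For compact $X$, the single function $1$ will do.) For small $\varepsilon_j>0$ set
\[ \omega(t,x)=\sum_j\chi_j(x)\,\varepsilon_j\,\rho(t/\varepsilon_j),\qquad P=P_1-\omega(t,x)Q=P_2-\omega(-t,x)Q. \]
The pair $P$ is smooth, and by symmetry it suffices to consider $t\leq0$. There $P=P_1$ outside the sets $K_j=[-\varepsilon_j,0]\times\mathrm{supp}\,\chi_j$. The $j$-th summand contributes $-\varepsilon_j^{-1}\chi_j\rho''Q$ to $P''$, where derivatives of $\rho$ are evaluated at $t/\varepsilon_j$. Its contribution to $P$ itself is $O(\varepsilon_j)$, and its other contributions to the 2-jet are $O((\chi_j+|d\chi_j|)\rho'+\varepsilon_j)$. Hence, once each $\varepsilon_j$ is below some bound $\bar\varepsilon_j$, equation \eqref{EQ:second} gives
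\[ \BE_q(P)\geq\BE_q(P_1)+\sum_j\Big(c_j\varepsilon_j^{-1}\chi_j\rho''-C_j(\chi_j+|d\chi_j|)\rho'-C_j\varepsilon_j\Big)h_1. \]
The sum runs over those $j$ for which $K_j$ contains the point, and $c_j,C_j>0$ are independent of all $\varepsilon_i$.

On the compact set $[-1,0]\times\mathrm{supp}\,\chi_j$, the continuous function $(\chi_j+|d\chi_j|)\rho'$ vanishes wherever $\chi_j\rho''$ does, since $\rho'(-1)=0$ and $d\chi_j=0$ at the zeros of $\chi_j$. So the negative part of the $j$-th bracket tends to $0$ uniformly as $\varepsilon_j\to0$. Choose $\varepsilon_j$ so that it is less than $2^{-j}$ times the least eigenvalue of $\BE_q(P_1)$ on $[-\bar\varepsilon_j,0]\times\mathrm{supp}\,\chi_j$. Then $\BE_q(P)>0$.
\end{proof}

\end{document}
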